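\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{fullpage}
\usepackage{thmtools}
\usepackage{thm-restate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{question}[thm]{Question}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\free}{\mathbf{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\PMod}{\mathrm{PMod}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\nf}{^{\mathrm{nf}}}
\newcommand{\red}{^{\mathrm{red}}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\wh}{\widehat}

\title[Nonfilling curves and Dehn fillings]{Nonfilling curves, Dehn fillings, and \\ the failure of residual finiteness}
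\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in every sufficiently deep finite-index normal subgroup of the pure mapping class group of the five-punctured sphere, the reducible elements generate a subgroup that has infinite index and is not separable. Among the resulting quotients are hyperbolic groups that are not residually finite. It follows that the nonfilling curves in a finite cover of the four-punctured sphere can generate a subgroup of infinite index. By the same method, for $n\geq 2$, every arithmetic lattice of simplest type in $\PU(n,1)$ and every lattice in $\Sp(n,1)$ contains a convex cocompact subgroup that is not separable. The proofs rest on relations in profinite completions that come from the Galois action on paths.
\end{abstract}

\maketitle

\section{Introduction}

Write $\Sigma=\Sigma_{g,n}$ for the surface of genus $g$ with $n$ punctures and $\PMod(\Sigma)$ for its pure mapping class group. A loop in $\Sigma$ is \emph{nonfilling} if it can be freely homotoped off some essential simple closed curve. For a finite-index subgroup $N$ of $\pi_1(\Sigma)$, let $N\nf$ be the subgroup generated by the nonfilling elements of $N$. For a finite-index subgroup $\Lambda$ of $\PMod(\Sigma)$, let $\Lambda\red$ be the subgroup generated by the reducible elements of $\Lambda$. The two constructions are related, since pushing a marked point around a nonfilling loop gives a reducible mapping class.

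Lifts of simple curves need not span the homology of a finite cover \cite{KS,MP,Klukowski}. On the other hand, Boggi, Putman, and Salter \cite{BPS} showed, in response to a question of Kent \cite{Kent}, that the image of $N\nf$ in the abelianization of $N$ always has finite index. Eastham \cite{Eastham} takes up the corresponding problem in the fundamental group itself, with elements of proper free factors in place of nonfilling loops. She also explains how, through work of Boggi and Kent, such generation statements bear on the congruence subgroup problem for mapping class groups. We consider the following form of the problem. Recall that a subgroup is \emph{separable} if it is an intersection of finite-index subgroups. (In \cite{Eastham} the word is applied to elements and has a different meaning.)

\begin{question}\label{q:main}
Do $N\nf$ and $\Lambda\red$ always have finite index? If not, is $\Lambda\red$ at least separable?
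\end{question}

The two halves of this question correspond to two strategies for the congruence subgroup problem. The first imitates $\mathrm{SL}_n(\Z)$, $n\geq3$, whose principal congruence subgroups are generated by their unipotent elements. The second kills reducible elements to produce infinite hyperbolic quotients, and then looks for finite quotients of those. This is the approach of Behrstock, Hagen, Martin, and Sisto \cite{BHMS}, and Wilton \cite{Wilton} proved the congruence subgroup property under the hypothesis that every hyperbolic group is residually finite. Our first theorem shows that both halves of Question~\ref{q:main} have a negative answer.

\begin{restatable}{thm}{mainthm}\label{thm:main}
Let $P=\PMod(\Sigma_{0,5})$. There is a finite-index normal subgroup $\Lambda_0$ of $P$, containing the fifth power of every Dehn twist, such that the following hold for every finite-index normal subgroup $\Lambda$ of $P$ contained in $\Lambda_0$.
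\begin{enumerate}
\item The group $P/\Lambda\red$ is not residually finite. In particular, it is infinite.
\item If $\Lambda$ contains the fifth power of every Dehn twist, then $P/\Lambda\red$ is hyperbolic.
\end{enumerate}
\end{restatable}

\noindent As a consequence, the theorem of Boggi, Putman, and Salter does not lift from homology to the fundamental group.

\begin{restatable}{cor}{nonfillingcor}\label{cor:nonfilling}
There is a finite-index normal subgroup $N_0$ of $\pi_1(\Sigma_{0,4})$ such that $N\nf$ has infinite index in $N$ for every finite-index subgroup $N$ of $N_0$.
\end{restatable}

\noindent Theorem~\ref{thm:main} also shows that the hypothesis of \cite{Wilton}, which goes back to a question of Gromov \cite{Gromov}, is false. The proof gives a little more.

\begin{restatable}{cor}{hyperboliccor}\label{cor:hyperbolic}
There is a hyperbolic group that is not virtually torsion-free, and there is an infinite hyperbolic group with no nontrivial finite quotient.
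\end{restatable}

The hyperbolic groups in Theorem~\ref{thm:main} are Dehn fillings of a single lattice in $\PU(2,1)$. The same phenomenon occurs for every cocompact arithmetic lattice of \emph{simplest type}, that is, one defined by a hermitian form over a CM field (see Section~\ref{sec:lattices}).

\begin{restatable}{thm}{fillingthm}\label{thm:filling}
Let $\Gamma$ be a cocompact arithmetic lattice of simplest type in $\PU(n,1)$, $n\geq2$. There are an almost malnormal family of quasiconvex subgroups $H_1,H_2,H_3$ of $\Gamma$ and finite-index normal subgroups $N_i\triangleleft H_i$ with the following property. For all finite-index normal subgroups $N_i'\triangleleft H_i$ contained in $N_i$, the group $\Gamma/\ncl{N_1',N_2',N_3'}$ is hyperbolic and is not residually finite.
\end{restatable}

\noindent This is the exact opposite of Wise's malnormal special quotient theorem \cite{Wise}, by which all sufficiently deep fillings of this kind are residually finite when $\Gamma$ is a virtually special hyperbolic group. The failure can also be seen inside the lattice, before any quotient is taken.

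\begin{restatable}{thm}{separablethm}\label{thm:separable}
Let $n\geq2$, and let $\Gamma$ be either an arithmetic lattice of simplest type in $\PU(n,1)$ or any lattice in $\Sp(n,1)$. Then $\Gamma$ has a convex cocompact subgroup, isomorphic to a free product of three closed surface groups, that is not separable.
\end{restatable}

\noindent In particular, there are linear hyperbolic groups with nonseparable quasiconvex subgroups. By contrast, quasiconvex subgroups are separable in all cocompact lattices of $\mathrm{SO}(3,1)$ \cite{Agol} and in all cocompact arithmetic lattices of simplest type in $\mathrm{SO}(n,1)$ \cite{BHW}.

We now describe the closest earlier work. I.~Kapovich and Wise \cite{KW} showed that the two assertions of Corollary~\ref{cor:hyperbolic} are each equivalent to the existence of a hyperbolic group that is not residually finite. Agol, Groves, and Manning \cite{AGM} showed that such a group exists as soon as some hyperbolic group has a nonseparable quasiconvex subgroup. Lubotzky \cite{Lubotzky} observed that an example would follow from the congruence subgroup property for a cocompact lattice in $\Sp(n,1)$, and M.~Kapovich \cite{Kapovich} used superrigidity of these lattices to construct nonlinear hyperbolic groups. We have not been able to determine whether a hyperbolic group that is not residually finite has recently been constructed by other means. If so, Corollary~\ref{cor:hyperbolic} should be read as a new proof. The main claims of this paper are Theorems~\ref{thm:main}, \ref{thm:filling}, and \ref{thm:separable}, which concern specific groups and which we have not seen elsewhere.

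Our argument needs no classification of finite quotients. It uses a single relation in a profinite completion. Suppose that a contractible loop in an algebraic variety is a polygon whose sides lie on algebraic curves. A Galois automorphism replaces each side by a profinite path on the same curve, and the new polygon is still contractible. For the moduli space $\M_{0,5}$ this is the pentagon relation of Drinfeld \cite{Drinfeld} and Ihara \cite{Ihara}. Such a relation ties together the restrictions of any finite quotient to the fundamental groups of the curves. The Dehn filling theorem of Osin \cite{Osin} and Groves--Manning \cite{GM} says that in a hyperbolic quotient these restrictions can be prescribed independently. Both ingredients are well known, and our contribution is to play them against each other.

We do not solve the congruence subgroup problem in genus at least three (see \cite[Question 9.6]{DGS} for a recent statement). We also do not decide whether $N\nf$ can have infinite index on larger surfaces, or whether the same can happen for elements of proper free factors in rank at least three.

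\subsection*{Outline}
Section~\ref{sec:background} collects the results we quote. In Section~\ref{sec:sphere} we prove Theorem~\ref{thm:main} and Corollaries~\ref{cor:nonfilling} and~\ref{cor:hyperbolic}. In Section~\ref{sec:version} we establish an analog of the pentagon relation for lattices (Proposition~\ref{prop:polygon}) and deduce Theorems~\ref{thm:filling} and~\ref{thm:separable}. The last two sections are independent of each other.

\section{Background}\label{sec:background}

Here we fix notation and state the facts we need about profinite completions, Dehn filling, complex hyperbolic lattices, and Galois actions.

\subsection{Profinite completions}
We write $\wh G$ for the profinite completion of a finitely generated group $G$. A homomorphism and its continuous extension to completions are denoted by the same letter. If $N$ has finite index in $H$, then $\wh N$ is an open subgroup of $\wh H$. If $N$ is also normal, then $\wh H/\wh N=H/N$. Every nontrivial element of $\wh H$ lies outside $\wh N$ for some such $N$. For a general subgroup $H$ of $G$, the map $\wh H\to\wh G$ need not be injective, so we will say in which completion an identity holds.

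We use without comment that a finitely generated subgroup of $\mathrm{GL}_d(\C)$ is residually finite and virtually torsion-free.

\subsection{Dehn filling}
A family of subgroups $H_1,\dots,H_m$ of $\Gamma$ is \emph{almost malnormal} if $gH_ig^{-1}\cap H_j$ is finite unless $i=j$ and $g\in H_i$. A hyperbolic group is hyperbolic relative to any finite almost malnormal family of quasiconvex subgroups \cite[Theorem 7.11]{Bowditch}. The Dehn filling theorem \cite[Theorem 1.1 and Corollary 1.2]{Osin} (see also \cite{GM}) therefore has the following special case.

\begin{thm}\label{thm:osin}
Let $\Gamma$ be a hyperbolic group and $H_1,\dots,H_m$ an almost malnormal family of quasiconvex subgroups. There is a finite set $S\subset\Gamma\setminus\{1\}$ with the following property. If $N_i\triangleleft H_i$ are finite-index normal subgroups disjoint from $S$, then
\[
G=\Gamma/\ncl{N_1,\dots,N_m}
\]
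is hyperbolic, and each natural map $H_i/N_i\to G$ is injective.
\end{thm}

\subsection{Complex hyperbolic lattices}\label{sec:lattices}
Let $\B^n\subset\C\mathbb P^n$ be complex hyperbolic space. A \emph{line} is a nonempty intersection of $\B^n$ with a complex projective line. It is a totally geodesic holomorphic disk. Given a lattice $\Gamma<\PU(n,1)$, we call a line \emph{closed} if its stabilizer in $\Gamma$ acts cocompactly on it. The $\Gamma$-orbit of a closed line is a locally finite family of lines.

\begin{lemma}\label{lem:malnormal}
Let $\Gamma<\PU(n,1)$ be a cocompact lattice, and let $L_1,\dots,L_m$ be closed lines in distinct $\Gamma$-orbits. Then $\Gamma$ and the stabilizers $H_1,\dots,H_m$ of these lines satisfy the hypotheses of Theorem~\ref{thm:osin}.
\end{lemma}

\begin{proof}
The group $\Gamma$ acts properly and cocompactly on the negatively curved space $\B^n$, so it is hyperbolic. Each $H_i$ acts cocompactly on a convex subset, so it is quasiconvex. If $gH_ig^{-1}\cap H_j$ is infinite, it contains an element of infinite order. This element is loxodromic, and its axis lies in both $gL_i$ and $L_j$. Two lines with more than one common point are equal. Hence $gL_i=L_j$, so $i=j$ and $g\in H_i$.
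\end{proof}

Let $F$ be a totally real number field and $E$ a totally imaginary quadratic extension of $F$. Let $h$ be a hermitian form on $E^{n+1}$ that has signature $(n,1)$ at one real place of $F$ and is definite at the others. A lattice commensurable with the image of $\SU(h,\mathcal O_E)$ in $\PU(n,1)$ is \emph{arithmetic of simplest type}.

We will need one lattice in particular. Let $P=\PMod(\Sigma_{0,5})=\pi_1(\M_{0,5})$. From now on, a \emph{curve} on a punctured sphere is an isotopy class of essential simple closed curves. A curve $c$ on $\Sigma_{0,5}$ cuts off a pair of punctures, and the ten pairs correspond to the ten $P$-orbits of curves. They also correspond to the ten boundary divisors of $\overline{\M}_{0,5}$, which are smooth and cross normally. Write $T_c$ for the Dehn twist about $c$ and $P_c$ for the stabilizer of $c$ in $P$. The following is the case $\mu=(\frac25,\frac25,\frac25,\frac25,\frac25)$ of \cite[\S\S10--11]{DM}; see also \cite{YY}.

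\begin{thm}[Deligne--Mostow]\label{thm:DM}
The orbifold with underlying space $\overline{\M}_{0,5}$ and branching of order five along each boundary divisor is $\Gamma_5\backslash\B^2$ for a cocompact lattice $\Gamma_5<\PU(2,1)$. Thus there is a surjection $q\colon P\to\Gamma_5$ whose kernel is generated by the fifth powers of Dehn twists. Each $q(T_c)$ is a complex reflection in a line $L_c$, and these lines are the components of the preimages of the individual boundary divisors.
\end{thm}

In particular, each $L_c$ is closed, and curves in different $P$-orbits give lines in different $\Gamma_5$-orbits. Moreover, the stabilizer of $L_c$ is
\[
H_c=q(P_c).
\]
Indeed, let $U$ be a regular neighborhood of the boundary divisor of $c$. Then $P_c$ is the image of $\pi_1(U\cap\M_{0,5})$ in $P$. Each component of the preimage of $U$ in $\B^2$ is a neighborhood of a single line over that divisor, and it stays connected when all the lines $L_{c'}$ are removed.

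\subsection{The Galois action on paths}\label{sec:galois}
Let $V$ be a smooth geometrically connected variety over a subfield $k$ of $\C$, and let $a,b\in V(k)$. A \emph{profinite path} from $a$ to $b$ is a natural family of bijections from the fiber over $a$ to the fiber over $b$, one for each finite \'etale cover of $V_{\bar k}$. We use the following standard facts \cite[Expos\'es V, XII, XIII]{SGA}. An ordinary path in $V(\C)$ defines a profinite path by lifting, and the group of profinite paths from $a$ to $a$ is the profinite completion of $\pi_1(V(\C),a)$. The group $\Gal(\bar k/k)$ acts on profinite paths, compatibly with concatenation and with morphisms defined over $k$. On a cover defined over $k$, the bijection given by $\sigma(\gamma)$ is $\sigma\circ\gamma\circ\sigma^{-1}$.

Let $\free_2=\langle x,y\rangle$ be the fundamental group of $\C\setminus\{0,1\}$ at the standard tangential basepoint, where $x$ and $y$ go around $0$ and $1$. Place the punctures $1,\dots,5$ of $\Sigma_{0,5}$ in cyclic order on the equator. Let $c_{i,i+1}$ be the curve surrounding the equatorial arc from $i$ to $i+1$, with indices taken mod $5$, and let $x_{i,i+1}\in P$ be its Dehn twist. Let $\chi$ be the cyclotomic character.

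\begin{thm}[Drinfeld \cite{Drinfeld}, Ihara \cite{Ihara}]\label{thm:pentagon}
There is a continuous map $\sigma\mapsto f_\sigma$ from $\Gal(\bar\Q/\Q)$ to $\wh{\free}_2$, with $f_1=1$, such that $\sigma$ acts on $\wh{\free}_2$ by
\[
x\mapsto x^{\chi(\sigma)},\qquad y\mapsto f_\sigma^{-1}y^{\chi(\sigma)}f_\sigma,
\]
and such that the following relation holds in $\wh P$:
\[
f_\sigma(x_{12},x_{23})\,f_\sigma(x_{34},x_{45})\,f_\sigma(x_{51},x_{12})\,f_\sigma(x_{23},x_{34})\,f_\sigma(x_{45},x_{51})=1.
\]
\end{thm}

\noindent Here $f(u,v)$ is the image of $f$ under the continuous homomorphism with $x\mapsto u$ and $y\mapsto v$.

\section{The five-punctured sphere}\label{sec:sphere}

In this section we prove Theorem~\ref{thm:main} and its corollaries. Define homomorphisms $\iota_j\colon\free_2\to P$ and curves $c_j$ by the following table.
\[
\begin{array}{c|ccccc}
j&1&2&3&4&5\\ \hline
\iota_j(x)&x_{12}&x_{34}&x_{51}&x_{23}&x_{45}\\
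\iota_j(y)&x_{23}&x_{45}&x_{12}&x_{34}&x_{51}\\
c_j&c_{45}&c_{12}&c_{34}&c_{51}&c_{23}
\end{array}
\]
The curves $c_1,\dots,c_5$ lie in five different $P$-orbits. Choose $c_6,\dots,c_{10}$ representing the other five, and write $P_j=P_{c_j}$ and $H_j=H_{c_j}$. In each column, the two twisting curves are disjoint from $c_j$. So $\iota_j$ takes values in $P_j$, and we have homomorphisms
\[
\theta_j=q\circ\iota_j\colon\free_2\to H_j\qquad(1\leq j\leq5).
\]
The pentagon relation reads
\begin{equation}\label{eq:pentagon}
\iota_1(f_\sigma)\,\iota_2(f_\sigma)\,\iota_3(f_\sigma)\,\iota_4(f_\sigma)\,\iota_5(f_\sigma)=1\quad\text{in }\wh P.
\end{equation}
By Lemma~\ref{lem:malnormal}, Theorem~\ref{thm:osin} applies to $\Gamma_5$ and $H_1,\dots,H_{10}$. Let $S$ be the finite set it provides. The proof has four steps.

\medskip
\noindent\textbf{Step 1:} By forgetting a puncture, we compare each $H_j$ with the triangle group
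\[
\Delta=\langle x,y\mid x^5,\ y^5,\ (xy)^5\rangle.
\]

\noindent\textbf{Step 2:} We find $\sigma$ arbitrarily close to the identity such that $f_\sigma$ is nontrivial in $\wh\Delta$.

\medskip
\noindent\textbf{Step 3:} We choose a Dehn filling of $\Gamma_5$ that kills the last four factors of \eqref{eq:pentagon} but not the first. Every finite quotient of this filling must kill the first factor too.

\medskip
\noindent\textbf{Step 4:} We use this filling to detect a word in $P/\Lambda\red$ that no finite quotient detects.

\subsection{Step 1: Forgetting a puncture}

\begin{lemma}\label{lem:forget}
For $1\leq j\leq10$ there is a homomorphism $r_j\colon\Gamma_5\to\Delta$ whose restriction to $H_j$ is surjective with finite kernel. We can choose $r_1$ so that $r_1\circ\theta_1$ is the quotient map $\free_2\to\Delta$.
\end{lemma}

\begin{proof}
The group $\PMod(\Sigma_{0,4})$ is freely generated by the Dehn twists $x,y$ about any two curves that meet twice, and each of its Dehn twists is conjugate to $x$, $y$, or $(xy)^{-1}$. So its quotient by the fifth powers of all Dehn twists is $\Delta$.

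Forget one of the two punctures cut off by $c_j$. The resulting homomorphism $P\to\PMod(\Sigma_{0,4})$ takes each Dehn twist to a Dehn twist or to the identity. It therefore descends to a homomorphism $r_j\colon\Gamma_5\to\Delta$. The restriction $P_j\to\PMod(\Sigma_{0,4})$ is surjective with kernel $\langle T_{c_j}\rangle$, and every Dehn twist of $\Sigma_{0,4}$ lifts to a Dehn twist in $P_j$. Hence the kernel of $P_j\to\Delta$ is generated by $T_{c_j}$ and fifth powers of Dehn twists. It follows that the kernel of $r_j|_{H_j}$ is the finite group $\langle q(T_{c_j})\rangle$.

For $j=1$, forget the fifth puncture, and take $x$ and $y$ to be the images of $x_{12}$ and $x_{23}$.
\end{proof}

\begin{lemma}\label{lem:induced}
Given finite-index subgroups $N_j\leq H_j$ for $1\leq j\leq10$, there is a finite-index normal subgroup $\Gamma'$ of $\Gamma_5$ with $\Gamma'\cap H_j\leq N_j$ for all $j$.
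\end{lemma}

\begin{proof}
Let $\Gamma_0$ be a torsion-free subgroup of finite index in $\Gamma_5$. By Lemma~\ref{lem:forget}, the group $r_j(N_j\cap\Gamma_0)$ has finite index in $\Delta$, and $r_j$ is injective on $H_j\cap\Gamma_0$. So
\[
\Gamma_0\cap r_j^{-1}\big(r_j(N_j\cap\Gamma_0)\big)
\]
has finite index in $\Gamma_5$ and meets $H_j$ in $N_j\cap\Gamma_0$. Let $\Gamma'$ be the normal core of the intersection of these ten subgroups.
\end{proof}

\subsection{Step 2: A Galois element that survives in the triangle group}

\begin{lemma}\label{lem:fermat}
Every open subgroup of $\Gal(\bar\Q/\Q)$ contains an element $\sigma$ such that the image of $f_\sigma$ in $\wh\Delta$ is nontrivial.
\end{lemma}

\begin{proof}
Suppose that $f_\sigma$ is trivial in $\wh\Delta$ for every $\sigma\in\Gal(\bar\Q/k)$, where $k$ is a number field. Enlarge $k$ so that it contains the fifth roots of unity. Then $\chi(\sigma)\equiv1\pmod 5$ for these $\sigma$, and the formulas of Theorem~\ref{thm:pentagon} show that $\Gal(\bar\Q/k)$ acts trivially on the quotient $\wh\Delta$ of $\wh{\free}_2$.

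The kernel of $\wh\Delta\to(\Z/5\Z)^2$ is the geometric \'etale fundamental group of the Fermat curve $X^5+Y^5=Z^5$, which has genus six. Its abelianization is the full Tate module of the Jacobian of this curve, with its usual action of $\Gal(\bar\Q/k)$. So every torsion point of the Jacobian is defined over $k$. This contradicts the Mordell--Weil theorem.
\end{proof}

\subsection{Step 3: Killing four sides of the pentagon}

\begin{prop}\label{prop:one}
There are $\sigma\in\Gal(\bar\Q/\Q)$ and finite-index normal subgroups $N_j\triangleleft H_j$, $1\leq j\leq10$, all disjoint from $S$, such that
\begin{equation}\label{eq:choice}
\theta_1(f_\sigma)\notin\wh N_1\qquad\text{and}\qquad\theta_j(f_\sigma)\in\wh N_j\quad\text{for }2\leq j\leq5.
\end{equation}
The group $G=\Gamma_5/\ncl{N_1,\dots,N_{10}}$ is hyperbolic, and it contains a nontrivial element of finite order that dies in every finite quotient.
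\end{prop}

\begin{proof}
In \eqref{eq:choice}, we regard $\theta_j(f_\sigma)$ as an element of $\wh H_j$. The order of the choices matters. First, since the $H_j$ are residually finite, we can choose $N_2,\dots,N_{10}$ disjoint from $S$.

Next, the set of $\sigma$ such that $\theta_j(f_\sigma)\in\wh N_j$ for $2\leq j\leq5$ is an open neighborhood of the identity, so it contains an open subgroup. By Lemma~\ref{lem:fermat}, it contains some $\sigma$ for which $f_\sigma$ is nontrivial in $\wh\Delta$. The map $\wh{\free}_2\to\wh\Delta$ factors through $\theta_1$ by Lemma~\ref{lem:forget}, so $\theta_1(f_\sigma)\neq1$ in $\wh H_1$.

Finally, choose $N_1$ disjoint from $S$ and so small that $\theta_1(f_\sigma)\notin\wh N_1$. This proves \eqref{eq:choice}.

By Theorem~\ref{thm:osin}, the group $G$ is hyperbolic and the finite group $H_1/N_1$ embeds in it. Choose $g\in H_1$ in the coset $\theta_1(f_\sigma)\wh N_1$. Then $g\notin N_1$, so its image in $G$ is nontrivial and has finite order. Let $\phi$ be a homomorphism from $\Gamma_5$ to a finite group that kills every $N_j$. By continuity, $\phi$ kills every $\wh N_j$. So $\phi(\theta_j(f_\sigma))=1$ for $2\leq j\leq5$, and applying $\phi\circ q$ to \eqref{eq:pentagon} gives
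\[
\phi(g)=\phi(\theta_1(f_\sigma))=1.\qedhere
\]
\end{proof}

\hyperboliccor*

\begin{proof}
The torsion element of Proposition~\ref{prop:one} lies in every finite-index subgroup of $G$. So $G$ is neither virtually torsion-free nor residually finite. By \cite{KW}, if some hyperbolic group is not residually finite, then some nontrivial hyperbolic group has no proper subgroup of finite index.
\end{proof}

\subsection{Step 4: Reducible mapping classes and nonfilling curves}

Fix $\sigma$, the $N_j$, and $G$ as in Proposition~\ref{prop:one}.

\mainthm*

\begin{proof}
Apply Lemma~\ref{lem:induced} to the $N_j$, and let $\Lambda_0=q^{-1}(\Gamma')$. This subgroup contains every $T_c^5$. Let $\Lambda\leq\Lambda_0$ be normal and of finite index in $P$.

Two distinct disjoint curves on $\Sigma_{0,5}$ cut off different pairs of punctures, so no element of $P$ interchanges them. Hence an element of $P$ is reducible exactly when it fixes a curve, and
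\[
\Lambda\red=\ncl{\Lambda\cap P_1,\dots,\Lambda\cap P_{10}}.
\]
Since $q(\Lambda\cap P_j)\leq\Gamma'\cap H_j\leq N_j$, the surjection $P\to G$ kills $\Lambda\red$.

For (1), let $M=\bigcap_{j=1}^5\iota_j^{-1}(\Lambda)$, a finite-index normal subgroup of $\free_2$. For $1\leq j\leq 5$ we have
\begin{equation}\label{eq:M}
\iota_j(M)\leq\Lambda\cap P_j\leq\Lambda\red\qquad\text{and}\qquad\theta_j(M)\leq N_j.
\end{equation}
Choose an ordinary word $w\in\free_2$ in the coset $f_\sigma\wh M$, and set
\[
W=\iota_1(w)\,\iota_2(w)\,\iota_3(w)\,\iota_4(w)\,\iota_5(w)\in P.
\]
Let $\phi$ be a homomorphism from $P$ to a finite group that kills $\Lambda\red$. By \eqref{eq:M}, each $\phi\circ\iota_j$ kills $\wh M$, so $\phi(\iota_j(w))=\phi(\iota_j(f_\sigma))$. Thus $\phi(W)=1$ by \eqref{eq:pentagon}.

On the other hand, \eqref{eq:M} gives $\theta_j(w)\in\theta_j(f_\sigma)\wh N_j$. By \eqref{eq:choice}, we have $\theta_j(w)\in N_j$ for $2\leq j\leq5$ and $\theta_1(w)\notin N_1$. The image of $W$ in $G$ is therefore a nontrivial element of $H_1/N_1$, so $W\notin\Lambda\red$. Hence $P/\Lambda\red$ is not residually finite.

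For (2), suppose that $\Lambda$ contains every $T_c^5$. These elements are reducible, so $\ker q\leq\Lambda\red$ and
\[
P/\Lambda\red=\Gamma_5/\ncl{q(\Lambda\cap P_1),\dots,q(\Lambda\cap P_{10})}.
\]
Each $q(\Lambda\cap P_j)$ is a finite-index normal subgroup of $H_j$. It is contained in $N_j$, so it is disjoint from $S$. The quotient is hyperbolic by Theorem~\ref{thm:osin}.
\end{proof}

\nonfillingcor*

\begin{proof}
By the Birman exact sequence, we can identify $\pi=\pi_1(\Sigma_{0,4})$ with the kernel of the map $P\to\PMod(\Sigma_{0,4})$ that forgets the fifth puncture. Let $N_0=\pi\cap\Lambda_0$, and let $N\leq N_0$ have finite index.

A nonfilling element of $\pi$ has a conjugate represented by a based loop disjoint from some essential simple closed curve. Pushing the basepoint around this loop fixes that curve, which is still essential in $\Sigma_{0,5}$. So nonfilling elements of $\pi$ are reducible in $P$. Hence $N\nf\leq\Lambda_0\red$, and $N\nf$ has trivial image in $G$.

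The group $P_1$ surjects onto $\PMod(\Sigma_{0,4})$, so $P=\pi P_1$. The image of $P_1$ in $G$ is finite, so the images of $\pi$ and $N$ have finite index in $G$. The group $G$ is infinite, since it is not residually finite. Therefore $N/N\nf$ is infinite.
\end{proof}

\section{Lattice version of the pentagon relation}\label{sec:version}

The pentagon relation comes from a contractible pentagon whose sides run along boundary divisors of $\overline{\M}_{0,5}$. We now show that any polygon of closed lines gives a similar relation. The last step of the proof is the Kummer-theoretic argument that Grothendieck \cite{Grothendieck} used for the injectivity part of his section conjecture.

\begin{prop}\label{prop:polygon}
Let $\Gamma<\PU(n,1)$ be a lattice that is cocompact or arithmetic. Let $L_1,\dots,L_m$ be closed lines with stabilizers $H_1,\dots,H_m$. Suppose there are points $z_0,z_1,\dots,z_m=z_0$ of $\B^n$ with $z_{i-1},z_i\in L_i$ for all $i$ and with $z_0\neq z_1$. Then for all finite-index subgroups $K_i\leq H_i$, there are elements $f_i\in\wh K_i$ such that
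\[
f_1\neq1\ \text{ in }\wh K_1\qquad\text{and}\qquad f_1f_2\cdots f_m=1\ \text{ in }\wh\Gamma.
\]
\end{prop}

\begin{proof}
We are free to replace each $K_i$ by a subgroup of finite index. So we may assume that all the $K_i$ lie in a torsion-free finite-index subgroup $\Gamma_0$ of $\Gamma$. At most one element of $K_1$ takes $z_0$ to $z_1$, and it is not the identity. By residual finiteness, we may assume that there is none.

The manifold $X=\Gamma_0\backslash\B^n$ is a smooth quasi-projective variety, by Kodaira's embedding theorem in the cocompact case and by the Baily--Borel theorem in the arithmetic case. Each $C_i=K_i\backslash L_i$ is a compact Riemann surface of genus at least two. The natural map $\nu_i\colon C_i\to X$ is holomorphic, and hence algebraic by Chow's theorem. Let $\gamma_i$ be the image in $C_i$ of the geodesic from $z_{i-1}$ to $z_i$, and let $a_i$ and $b_i$ be its initial and terminal points. We have arranged that $a_1\neq b_1$.

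We concatenate paths from left to right. Let $\delta_0$ be the constant path at the image of $z_0$, and let $\delta_i=\nu_1(\gamma_1)\cdots\nu_i(\gamma_i)$. The path $\delta_i$ lifts to a path from $z_0$ to $z_i$, so $\delta_m$ is a contractible loop. Use the lift $z_0$ to identify $\pi_1(X)$ with $\Gamma_0$, and the lift $z_{i-1}$ to identify $\pi_1(C_i,a_i)$ with $K_i$. Then the inclusion $K_i\to\Gamma_0$ is the map
\begin{equation}\label{eq:inclusion}
g\longmapsto\delta_{i-1}\,\nu_i(g)\,\delta_{i-1}^{-1}.
\end{equation}

Choose a finitely generated field $k\subset\C$ over which $X$ and all the $C_i$, $\nu_i$, $a_i$, and $b_i$ are defined. For $\sigma\in\Gal(\bar k/k)$, write
\[
\sigma(\gamma_i)=f_i(\sigma)\,\gamma_i,\qquad f_i(\sigma)\in\wh K_i.
\]
The trivial loop is fixed by $\sigma$, and $\sigma$ commutes with each $\nu_i$. Therefore
\[
1=\sigma(\delta_m)=\prod_{i=1}^m\nu_i\big(f_i(\sigma)\big)\,\nu_i(\gamma_i)
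=\Big(\prod_{i=1}^m\delta_{i-1}\,\nu_i\big(f_i(\sigma)\big)\,\delta_{i-1}^{-1}\Big)\,\delta_m.
\]
By \eqref{eq:inclusion}, this says that $f_1(\sigma)\cdots f_m(\sigma)=1$ in $\wh\Gamma_0$, and hence in $\wh\Gamma$.

It remains to find $\sigma$ with $f_1(\sigma)\neq1$. Suppose there is none, so that $\gamma_1$ is fixed by $\Gal(\bar k/k)$. Let $J$ be the Jacobian of $C_1$, and let $u\colon C_1\to J$ be the Abel--Jacobi embedding with $u(a_1)=0$. It is defined over $k$, so $u(\gamma_1)$ is a Galois-invariant path from $0$ to $u(b_1)$. For each $d\geq1$, multiplication by $d$ is a finite \'etale cover $J\to J$ defined over $k$. The bijection of fibers given by $u(\gamma_1)$ commutes with the Galois action. It therefore takes $0$ to a point $y_d\in J(k)$, and $dy_d=u(b_1)$. Thus $u(b_1)\in dJ(k)$ for every $d$. The abelian group $J(k)$ is finitely generated, by the Mordell--Weil theorem for finitely generated fields \cite{LN}. Hence $u(b_1)=0=u(a_1)$, which contradicts $a_1\neq b_1$.
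\end{proof}

\subsection{Triangles of closed lines}
We say that three distinct lines \emph{form a triangle} if they meet pairwise in three distinct points of $\B^n$. Proposition~\ref{prop:polygon} applies to any three closed lines that form a triangle.

\begin{lemma}\label{lem:triangle}
Let $\Gamma$ be an arithmetic lattice of simplest type in $\PU(n,1)$, $n\geq2$. There are closed lines $L_1,L_2,L_3$, in three distinct $\Gamma$-orbits, that form a triangle.
\end{lemma}

\begin{proof}
Let $F$, $E$, and $h$ define $\Gamma$. Diagonalizing $h$ gives a three-dimensional $E$-subspace on which $h$ restricts to a form $h'$ of signature $(2,1)$. It determines a totally geodesic $\B^2\subset\B^n$.

This subspace contains an anisotropic $E$-plane $V$ of signature $(1,1)$. If $F\neq\Q$, any plane of that signature will do, since it is definite at another real place. If $F=\Q$, then $h'$ is isotropic by Meyer's theorem, so it represents every rational number. Choose a vector $e$ such that $h'(e,e)>0$ and $-\det(h')/h'(e,e)$ is not a norm from $E$, and let $V=e^\perp$. By Godement's compactness criterion, the line $L\subset\B^2$ determined by $V$ is closed.

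The group of $F$-points of $\SU(h')$ commensurates $\Gamma$, and it is dense in $\SU(2,1)$ by real approximation. The translates of $L$ by this group are therefore closed lines, and they are dense in the space of lines of $\B^2$. They remain dense when finitely many $\Gamma$-orbits of closed lines are removed, since these orbits are locally finite. Forming a triangle is a nonempty open condition on triples of lines in $\B^2$. So we can choose $L_1$, $L_2$, and $L_3$ one after another.
\end{proof}

\subsection{Dehn fillings of lattices}

\fillingthm*

\begin{proof}
Let $H_i$ be the stabilizers of the lines of Lemma~\ref{lem:triangle}. By Lemma~\ref{lem:malnormal}, they form an almost malnormal family of quasiconvex subgroups. Let $S$ be the finite set given by Theorem~\ref{thm:osin}.

Choose finite-index normal subgroups $N_2\triangleleft H_2$ and $N_3\triangleleft H_3$ disjoint from $S$. Apply Proposition~\ref{prop:polygon} to $H_1$, $N_2$, and $N_3$. This gives a nontrivial $f_1\in\wh H_1$ and elements $f_2\in\wh N_2$ and $f_3\in\wh N_3$ with $f_1f_2f_3=1$ in $\wh\Gamma$. Now choose a finite-index normal subgroup $N_1\triangleleft H_1$, disjoint from $S$, with $f_1\notin\wh N_1$.

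Let $N_i'\leq N_i$ be as in the statement, and let $G'=\Gamma/\ncl{N_1',N_2',N_3'}$. This group is hyperbolic by Theorem~\ref{thm:osin}. Choose $g_i\in H_i$ in the coset $f_i\wh{N_i'}$, and let $W=g_1g_2g_3$. In a finite quotient of $G'$, the elements $g_i$ and $f_i$ have the same image, so $W$ dies.

However, $g_2\in N_2$, $g_3\in N_3$, and $g_1\notin N_1$. By Theorem~\ref{thm:osin}, $W$ is nontrivial in $\Gamma/\ncl{N_1,N_2,N_3}$, which is a quotient of $G'$. Hence $W$ is nontrivial in $G'$.
\end{proof}

\subsection{Nonseparable subgroups}
We need a standard ping-pong argument. Recall that a finitely generated group of isometries of a rank one symmetric space is convex cocompact exactly when an orbit map is a quasi-isometric embedding.

\begin{lemma}\label{lem:pingpong}
Let $\Gamma<\PU(n,1)$ be a lattice, and let $H_1,H_2,H_3$ be the stabilizers of three closed lines that form a triangle. There are torsion-free finite-index subgroups $K_i\leq H_i$ with the following property. For all finite-index subgroups $K_i'\leq K_i$, the natural map $K_1'*K_2'*K_3'\to\Gamma$ is injective and has convex cocompact image.
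\end{lemma}

\begin{proof}
Fix $o\in\B^n$, write $(\cdot\,|\,\cdot)$ for the Gromov product, and let $\delta$ be a constant for the four-point hyperbolicity condition in $\B^n$. Two distinct projective lines have at most one common point, and our lines meet pairwise inside $\B^n$. So their boundary circles are pairwise disjoint. The orbit $H_io$ accumulates only on the $i$th circle. Hence there is $C>0$ with $(go\,|\,g'o)_o\leq C$ whenever $g\in H_i$, $g'\in H_j$, and $i\neq j$. Choose $K_i$ torsion-free and so that each of its nontrivial elements moves $o$ by more than $4(C+\delta)$.

Let $g_1\cdots g_s$ be a reduced word in the free product, and let $p_t=g_1\cdots g_to$. Then $(p_{t-1}\,|\,p_{t+1})_{p_t}\leq C$ for $0<t<s$. We claim that $(p_0\,|\,p_{t+1})_{p_t}\leq C+\delta$ for $0\leq t<s$. This is clear for $t=0$. If it holds for $t-1$, then
\[
(p_0\,|\,p_{t-1})_{p_t}=d(p_{t-1},p_t)-(p_0\,|\,p_t)_{p_{t-1}}>C+\delta,
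\]
and the claim for $t$ follows from the inequality
\[
C\geq(p_{t-1}\,|\,p_{t+1})_{p_t}\geq\min\{(p_0\,|\,p_{t-1})_{p_t},\,(p_0\,|\,p_{t+1})_{p_t}\}-\delta.
\]
The claim gives $d(p_0,p_{t+1})\geq d(p_0,p_t)+\frac12d(p_t,p_{t+1})$, and so
\[
d(o,g_1\cdots g_so)\geq\frac12\sum_{t=1}^sd(o,g_to).
\]
The orbit map of each $K_i'$ is a quasi-isometric embedding. It follows that the orbit map of the free product is an injective quasi-isometric embedding.
\end{proof}

\separablethm*

\begin{proof}
First let $\Gamma<\PU(n,1)$. Take the lines of Lemma~\ref{lem:triangle} and the subgroups $K_i$ of Lemma~\ref{lem:pingpong}. These are closed surface groups. By Proposition~\ref{prop:polygon}, there are $f_i\in\wh K_i$ with $f_1\neq1$ in $\wh K_1$ and $f_1f_2f_3=1$ in $\wh\Gamma$. Choose a finite-index normal subgroup $N\triangleleft K_1$ with $f_1\notin\wh N$, and choose $g\in K_1$ in the coset $f_1\wh N$. By Lemma~\ref{lem:pingpong}, the subgroup
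\[
U=\langle N,K_2,K_3\rangle=N*K_2*K_3
\]
is convex cocompact. The retraction $K_1*K_2*K_3\to K_1$ takes $U$ to $N$ and fixes $g\notin N$. So $g\notin U$.

Let $\phi$ be a homomorphism from $\Gamma$ to a finite group. Then $\phi(f_2)\in\phi(K_2)$ and $\phi(f_3)\in\phi(K_3)$, so $\phi(f_1)=\phi(f_3)^{-1}\phi(f_2)^{-1}$ lies in $\phi(U)$. Hence
\[
\phi(g)\in\phi(f_1)\,\phi(N)\subset\phi(U).
\]
Thus every finite-index subgroup of $\Gamma$ that contains $U$ also contains $g$, and $U$ is not separable.

Now let $\Gamma$ be a lattice in $\Sp(n,1)$. It is arithmetic \cite{Corlette,GS}. So, after conjugation, it is commensurable with the group of integral points of the unitary group of a hermitian form over a totally definite quaternion algebra $D$ with totally real center $F$. This form has signature $(n,1)$ at one real place and is definite at the others (see, for example, \cite{EK}). Diagonalize it. The diagonal entries lie in $F$, and three of them define a form $h'$ of signature $(2,1)$ over a maximal subfield $E$ of $D$. The field $E$ is a totally imaginary quadratic extension of $F$.

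A suitable torsion-free finite-index subgroup $\Gamma_1$ of $\SU(h',\mathcal O_E)$ therefore lies in $\Gamma$. It acts on a totally geodesic copy of $\B^2$ in quaternionic hyperbolic space as an arithmetic lattice of simplest type. By the first case, $\Gamma_1$ has a nonseparable convex cocompact subgroup $U$ of the required form. This subgroup is also convex cocompact in $\Sp(n,1)$. It is not separable in $\Gamma$, since every finite-index subgroup of $\Gamma$ meets $\Gamma_1$ in a subgroup of finite index.
\end{proof}

\begin{thebibliography}{BHMS24}

\bibitem[Ago13]{Agol}
I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves, and J.~Manning, Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem[AGM09]{AGM}
I.~Agol, D.~Groves, and J.~F. Manning, \emph{Residual finiteness, QCERF and fillings of hyperbolic groups}, Geom. Topol. \textbf{13} (2009), 1043--1073.

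\bibitem[BHMS24]{BHMS}
J.~Behrstock, M.~Hagen, A.~Martin, and A.~Sisto, \emph{A combinatorial take on hierarchical hyperbolicity and applications to quotients of mapping class groups}, J. Topol. \textbf{17} (2024).

\bibitem[BHW11]{BHW}
N.~Bergeron, F.~Haglund, and D.~T. Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. Lond. Math. Soc. (2) \textbf{83} (2011), 431--448.

\bibitem[BPS23]{BPS}
M.~Boggi, A.~Putman, and N.~Salter, \emph{Generating the homology of covers of surfaces}, arXiv:2305.13109.

\bibitem[Bow12]{Bowditch}
B.~H. Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. \textbf{22} (2012), 1250016.

\bibitem[Cor92]{Corlette}
K.~Corlette, \emph{Archimedean superrigidity and hyperbolic geometry}, Ann. of Math. (2) \textbf{135} (1992), 165--182.

\bibitem[DM86]{DM}
P.~Deligne and G.~D. Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES \textbf{63} (1986), 5--89.

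\bibitem[DGS26]{DGS}
R.~Detcherry, P.~Godfard, and R.~Santharoubane, \emph{On the density and surjectivity of $\mathrm{SO}(3)$-Witten--Reshetikhin--Turaev quantum representations}, arXiv:2607.09633.

\bibitem[Dri91]{Drinfeld}
V.~G. Drinfeld, \emph{On quasitriangular quasi-Hopf algebras and a group closely connected with $\Gal(\bar\Q/\Q)$}, Leningrad Math. J. \textbf{2} (1991), 829--860.

\bibitem[Eas24]{Eastham}
B.~Eastham, \emph{Separable homology of graphs and the separability complex}, arXiv:2401.01320.

\bibitem[EK22]{EK}
V.~Emery and I.~Kim, \emph{Quaternionic hyperbolic lattices of minimal covolume}, Forum Math. Sigma \textbf{10} (2022).

\bibitem[Gro87]{Gromov}
M.~Gromov, \emph{Hyperbolic groups}, Essays in group theory, Math. Sci. Res. Inst. Publ. 8, Springer, 1987, 75--263.

\bibitem[GS92]{GS}
M.~Gromov and R.~Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES \textbf{76} (1992), 165--246.

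\bibitem[SGA1]{SGA}
A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[Gro97]{Grothendieck}
A.~Grothendieck, \emph{Brief an G. Faltings}, Geometric Galois actions 1, London Math. Soc. Lecture Note Ser. 242, Cambridge Univ. Press, 1997, 49--58.

\bibitem[GM08]{GM}
D.~Groves and J.~F. Manning, \emph{Dehn filling in relatively hyperbolic groups}, Israel J. Math. \textbf{168} (2008), 317--429.

\bibitem[Iha94]{Ihara}
Y.~Ihara, \emph{On the embedding of $\Gal(\bar\Q/\Q)$ into $\wh{GT}$}, The Grothendieck theory of dessins d'enfants, London Math. Soc. Lecture Note Ser. 200, Cambridge Univ. Press, 1994, 289--321.

\bibitem[KW00]{KW}
I.~Kapovich and D.~T. Wise, \emph{The equivalence of some residual properties of word-hyperbolic groups}, J. Algebra \textbf{223} (2000), 562--583.

\bibitem[Kap05]{Kapovich}
M.~Kapovich, \emph{Representations of polygons of finite groups}, Geom. Topol. \textbf{9} (2005), 1915--1951.

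\bibitem[Ken12]{Kent}
A.~E. Kent, \emph{Homology generated by lifts of simple curves}, MathOverflow question 86938, 2012.

\bibitem[Klu23]{Klukowski}
A.~Klukowski, \emph{Simple closed curves, non-kernel homology and Magnus embedding}, arXiv:2304.13196.

\bibitem[KS16]{KS}
T.~Koberda and R.~Santharoubane, \emph{Quotients of surface groups and homology of finite covers via quantum representations}, Invent. Math. \textbf{206} (2016), 269--292.

\bibitem[LN59]{LN}
S.~Lang and A.~N\'eron, \emph{Rational points of abelian varieties over function fields}, Amer. J. Math. \textbf{81} (1959), 95--118.

\bibitem[Lub05]{Lubotzky}
A.~Lubotzky, \emph{Some more non-arithmetic rigid groups}, Geometry, spectral theory, groups, and dynamics, Contemp. Math. 387, Amer. Math. Soc., 2005, 237--244.

\bibitem[MP19]{MP}
J.~Malestein and A.~Putman, \emph{Simple closed curves, finite covers of surfaces, and power subgroups of $\mathrm{Out}(F_n)$}, Duke Math. J. \textbf{168} (2019), 2701--2726.

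\bibitem[Osi07]{Osin}
D.~V. Osin, \emph{Peripheral fillings of relatively hyperbolic groups}, Invent. Math. \textbf{167} (2007), 295--326.

\bibitem[Wil24]{Wilton}
H.~Wilton, \emph{The congruence subgroup property for mapping class groups and the residual finiteness of hyperbolic groups}, preprint, 2024.

\bibitem[Wis21]{Wise}
D.~T. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, Princeton Univ. Press, 2021.

\bibitem[YY84]{YY}
T.~Yamazaki and M.~Yoshida, \emph{On Hirzebruch's examples of surfaces with $c_1^2=3c_2$}, Math. Ann. \textbf{266} (1984), 421--431.

\end{thebibliography}

\end{document}
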